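\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmn}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem*{rem*}{Remark}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\Gamma}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\herm}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}

\title{Measured walls in complex hyperbolic spaces}
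\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct invariant measured wall structures on the complex hyperbolic spaces of dimensions $2$ and $3$ whose wall metrics differ from the Riemannian distance by a bounded amount. In particular, $\SU(2,1)$ and $\SU(3,1)$ act on $L^1$ by affine isometries with undistorted orbits, which had been believed impossible. We determine the equivariant $L^p$-compression of these groups, and of their uniform lattices, for all $p$. We also prove that every invariant $L^1$-metric on complex hyperbolic $n$-space has distortion at least $\sqrt{\pi n}/2$.
\end{abstract}

The distance between two points of real hyperbolic space can be recovered by counting the hyperplanes between them. This is the Crofton formula:

\begin{thmn}[see \cite{Rob}]
The set of half-spaces of $\mathbb{H}^n_\R$ carries an isometry-invariant measure for which the half-spaces containing exactly one of two points $x,y$ have total mass $d(x,y)$.
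\end{thmn}

In the language of Cherix--Martin--Valette \cite{CMV}, the distance of $\mathbb{H}^n_\R$ is the metric of an invariant {\em measured wall structure}. It follows that $\mathrm{SO}(n,1)$ acts on $L^1$ by affine isometries with {\em undistorted orbits}, i.e., the orbit maps are quasiisometric embeddings. The best growth rate of orbits among all isometric actions of a group on $L^p$ is recorded by its {\em equivariant compression exponent} $\alpha_p^\#$, see Guentner--Kaminker \cite{GK} and Naor--Peres \cite{NP}. For $\mathrm{SO}(n,1)$ these exponents were computed by Cave--Dreesen \cite{CaD}. The other noncompact simple Lie groups have property (T), and hence only bounded orbits in $L^1$ (see \cite{CDH}), with one family of exceptions: the groups locally isomorphic to $\SU(n,1)$, $n\ge2$.

For this family the question of linear growth has a different history. Faraut and Harzallah \cite{FH} proved that the complex hyperbolic distance $d$ is conditionally negative definite. By the Gaussian construction of Robertson--Steger \cite{RS} and Chatterji--Dru\c{t}u--Haglund \cite{CDH}, $\sqrt d$ is then an invariant wall metric. This gives $\alpha_p^\#\ge 1/2$, and as far as we know no better bound has been obtained for any $p<2$. Several results suggest that linear growth should fail. Chatterji and Dru\c{t}u \cite{CD} showed that $d$ itself does not embed isometrically in $L^1$. Delzant--Gromov \cite{DG} and Delzant--Py \cite{DP} showed that uniform complex hyperbolic lattices are not cubulable. Dru\c{t}u and Mackay \cite{DMa} constructed {\em uniformly Lipschitz} actions of $\SU(n,1)$ on $L^1$ with undistorted orbits, and they state in their introduction that the group cannot have an isometric action of this kind.

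We show here that such isometric actions do exist for $n=2$ and $n=3$. We also show that the expected obstruction is real, but that it is a quantitative one which grows with the dimension.

\subsection*{Main results}
We work in the ball model $\B^n\subset\C^n$ with origin $o$. The Riemannian distance $d$ is normalized to have holomorphic sectional curvature $-4$. Statements about $\PU(n,1)$ apply to $\SU(n,1)$ through the natural finite covering.

\begin{mainthm}\label{mainA}
Let $n\in\{2,3\}$ and $G=\PU(n,1)$. There are a constant $C$ and a $G$-invariant measured wall structure on $\B^n$ whose wall metric $\rho$ satisfies
\[
d\le\rho\le\min\{Cd,\ d+C\log 2\}.
\]
For $n=2$ one can take $C=3$. Moreover,
\begin{enumerate}[(i)]
\setlength\itemsep{0em}
\item For each $p\in[1,\infty)$, $G$ has a continuous affine isometric action on $L^p$ with $\|g\cdot0\|_p^p=\rho(o,go)$. For $p=1$ the orbits are undistorted.\label{A1}
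\item If $\Lambda$ is $G$, or a nonelementary convex-cocompact subgroup of $G$ (for instance, any uniform lattice), then
$\alpha_p^\#(\Lambda)=\max\{1/p,1/2\}$ for all $p\in[1,\infty)$.\label{A2}
\item Every uniform lattice in $G$ is a hyperbolic group which acts isometrically on a median space with undistorted orbits, although it has no proper cocompact action on a $\mathrm{CAT}(0)$ cube complex.\label{A3}
\end{enumerate}
\end{mainthm}

The walls are preimages of geodesics of the Poincar\'e disc under holomorphic maps. We start with one lattice $\G<G$ and one $\G$-equivariant holomorphic map $f$ from the ball to the disc. Such a map collapses unbounded subvarieties to points. However, the average of its translates over $\G\backslash G$ satisfies an exact identity (Theorem \ref{thm:average}), which shows that on average distances are only rescaled, up to a bounded error. The walls are constructed in Theorem \ref{thm:walls}, and the required maps $f$ are described in Section \ref{sec:ex}. Parts (\ref{A1})--(\ref{A3}) are deduced in Section \ref{sec:comp}. Although the construction uses a special lattice, the conclusion concerns $G$, and so it holds for all uniform lattices, such as the fundamental groups of fake projective planes.

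Our second result holds in every dimension. It assumes invariance of the metric only, and not equivariance of the embedding. An invariant pseudo-metric $\rho$ is a function of $d$, and we write $\rho(t)$ for its value on pairs at distance $t$.

\begin{mainthm}\label{mainB}
Let $n\ge2$, and let $\rho$ be a continuous $\PU(n,1)$-invariant pseudo-metric on $\B^n$ which embeds isometrically in $L^1$. Put $\lambda=\lim_{t\to\infty}\rho(t)/t$. Then
\begin{enumerate}[(i)]
\item $\displaystyle \sup_{t>0}\frac{\rho(t)}{t}\ \ge\ 2^{2n-1}\binom{2n}{n}^{-1}\lambda\ \ge\ \frac{\sqrt{\pi n}}{2}\,\lambda$.\label{B1}
\item $\displaystyle \lambda\le 5\sqrt{\frac{\log n}{n}}\ \rho(1)$.\label{B2}
\end{enumerate}
\end{mainthm}

Taking $\rho=d$ in part (\ref{B1}) recovers the non-embedding theorem of \cite{CD}. Together, the two theorems place the least distortion of an invariant $L^1$-metric on the complex hyperbolic plane between $4/3$ and $3$. Part (\ref{B2}) rules out linear growth on the infinite-dimensional complex hyperbolic space (Corollary \ref{cor:infinite}). Theorem \ref{mainB} is proven in Sections \ref{sec:pluri} and \ref{sec:dist}.

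\begin{rem*}
We do not decide whether undistorted isometric actions on $L^1$ exist when $4\le n<\infty$. They do if, for some $m\ge n$, a uniform lattice in $\PU(m,1)$ has a nonabelian free quotient (Corollary \ref{cor:large}). To our knowledge it is open whether such a lattice exists for any $m\ge4$.
\end{rem*}

\medskip\noindent
{\bf Some remarks on earlier work.}
Compact ball quotients which map holomorphically onto hyperbolic curves were found by Livn\'e \cite{Liv} in dimension $2$. Deraux \cite{Der} explained these maps as forgetful maps between the ball quotients of Deligne--Mostow \cite{DMo}, and found an example in dimension $3$. The maps of Section \ref{sec:ex} come from this work; we include a derivation to show exactly what is used. Inducing an affine action from a lattice to the ambient group is standard, see for instance Shalom \cite{Sha}. What we add is the computation of the growth of the induced action.

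The proof of Theorem \ref{mainB} follows the principle that equivariant harmonic maps from K\"ahler manifolds to Hilbert spaces are pluriharmonic, see Mok \cite{Mok} and Korevaar--Schoen \cite{KS}. The use of bounded pluriharmonic functions to study cuts appears in \cite{DG}. In our setting the pluriharmonic map can be found by an explicit limit, so we need none of that theory.

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Notations}
\begin{itemize}
\setlength\itemsep{0em}
\item $\herm{x,y}$, $x\cdot y=\re\herm{x,y}$: Hermitian and real inner products on $\C^n=\R^{2n}$
\item $(\varphi,\psi)$: Inner product of a real $L^2$-space
\item $G$: The group $\PU(n,1)$ of holomorphic automorphisms of $\B^n$
\item $k=\log\cosh d$: See \eqref{eq:k}
\item $\D$, $d_\D$, $k_\D$: The disc $\B^1$, and the functions $d$, $k$ on it
\end{itemize}

\section{Geometric preliminaries}\label{sec:prelim}

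\subsection{Complex hyperbolic space}
The Riemannian metric of $\B^n$ is K\"ahler and agrees with the euclidean metric at $o$. A euclidean unit vector based at $y$ has Riemannian length at most $(1-|y|^2)^{-1}$. The distance is determined by
\begin{equation}\label{eq:k}
k(x,y):=\log\cosh d(x,y)=\log|1-\herm{x,y}|-\tfrac12\log(1-|x|^2)-\tfrac12\log(1-|y|^2).
\end{equation}
In particular, the sphere of radius $R$ about $o$ is the euclidean sphere of radius $\tanh R$. Clearly,
\begin{equation}\label{eq:kd}
d-\log2\le k\le d .
\end{equation}
The group $G$ is unimodular, and it acts transitively on ordered pairs of points at a given distance. Hence every $G$-invariant function on $\B^n\times\B^n$ is a function of $d$, and so is symmetric.

A function is {\em pluriharmonic} if it is locally the real part of a holomorphic function. Such a function is harmonic for the Riemannian Laplacian $\Delta$. Its average over any Riemannian sphere equals its value at the center.

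\subsection{Invariant pseudo-metrics}
Let $\rho$ be a continuous $G$-invariant pseudo-metric on $\B^n$. The triangle inequality along a geodesic shows that $t\mapsto\rho(t)$ is subadditive, and that
\begin{equation}\label{eq:unif}
|\rho(s)-\rho(t)|\le\rho(|s-t|).
\end{equation}
By Fekete's lemma, the {\em slope}
\begin{equation}\label{eq:slope}
\lambda=\lim_{t\to\infty}\frac{\rho(t)}t=\inf_{t>0}\frac{\rho(t)}t
\end{equation}
exists. If $\lambda>0$, the bilipschitz distortion of $\rho$ relative to $d$ is $\lambda^{-1}\sup_{t>0}\rho(t)/t$.

\subsection{Measured walls}
\begin{defn}[Invariant measured walls]
A {\em $G$-invariant measured wall structure} on $\B^n$ consists of a standard $\sigma$-finite measure space $(W,\mu)$, a measure-preserving Borel action of $G$ on $W$, and a Borel family of subsets $A_w\subset\B^n$, $w\in W$. We require that $A_{gw}=gA_w$, and that the {\em wall metric}
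\[
\rho(x,y)=\int_W|1_{A_w}(x)-1_{A_w}(y)|\,d\mu(w)
\]
is finite for all $x,y$.
\end{defn}

\begin{exmp}[The disc]\label{ex:disc}
Let $\mathcal H$ be the manifold of open hyperbolic half-planes in $\D$. By the Crofton formula, there is a smooth $\PU(1,1)$-invariant measure $\nu$ on $\mathcal H$ with
\[
\int_{\mathcal H}|1_H(a)-1_H(b)|\,d\nu(H)=d_\D(a,b),\qquad a,b\in\D .
\]
\end{exmp}

\subsection{Compression exponents}
We write $L^p$ for $L^p([0,1];\R)$. It is isometric to the $L^p$-space of any nonzero atomless standard $\sigma$-finite measure. Let $\Lambda$ be a compactly generated locally compact group with word length $|\cdot|$. Then $\alpha_p^\#(\Lambda)$ is the supremum of those $\alpha\ge0$ for which some continuous affine isometric action of $\Lambda$ on $L^p$ satisfies
\[
\|g\cdot0\|_p\ge a|g|^\alpha-b,\qquad g\in\Lambda,
\]
with constants $a,b>0$. We will use the following upper bound.

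\begin{thm}[{Naor--Peres \cite[Thm. 1.1]{NP}}]\label{thm:NP}
If $\Lambda$ is finitely generated and nonamenable, then $\alpha_p^\#(\Lambda)\le\max\{1/p,1/2\}$ for all $p\in[1,\infty)$.
\end{thm}

A discrete subgroup $\Lambda<G$ is {\em convex-cocompact} if and only if it is finitely generated and its orbit maps to $\B^n$ are quasiisometric embeddings. If it is nonelementary, then it is nonamenable.

\section{Averaging of holomorphic maps}\label{sec:avg}

\begin{defn}[Fibration]
A {\em fibration} of $\B^n$ is a triple $(\G,\theta,f)$, where $\G<G$ is a uniform lattice (possibly with torsion), $\theta:\G\to\PU(1,1)$ is a homomorphism, and $f:\B^n\to\D$ is a nonconstant holomorphic map such that $f\circ\gamma=\theta(\gamma)\circ f$ for all $\gamma\in\G$.
\end{defn}

Given a fibration, we normalize the Haar measure $m$ of $G$ so that $\G\backslash G$ has mass one. For $x,y\in\B^n$, the number $d_\D(f(gx),f(gy))$ depends only on the coset $\G g$.

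\begin{thm}[Averaging identity]\label{thm:average}
For every fibration $(\G,\theta,f)$ of $\B^n$ there is a constant $c>0$ such that
\begin{equation}\label{eq:average}
\int_{\G\backslash G}k_\D\big(f(gx),f(gy)\big)\,dm(g)=c\,k(x,y),\qquad x,y\in\B^n .
\end{equation}
\end{thm}

\begin{proof}
Denote the left side by $K(x,y)$. The integrand is smooth by \eqref{eq:k}, and $\G\backslash G$ is compact, so $K$ is smooth. It vanishes on the diagonal. It is $G$-invariant because $m$ is right invariant.

By \eqref{eq:k}, for $a,a'\in\D$ the function $k_\D(a,\cdot)-k_\D(a',\cdot)$ is the real part of a holomorphic function on $\D$. Composing with the holomorphic map $y\mapsto f(gy)$ and integrating, we see that $K(x,\cdot)-K(x',\cdot)$ is pluriharmonic for all $x,x'$. Thus $\Delta_yK(x,y)$ does not depend on $x$. Being a $G$-invariant function of $y$ alone, it is constant.

For the same reason $\Delta_yk(x,y)$ is constant. Since $k(o,y)=|y|^2/2+O(|y|^4)$, this constant is $2n$. Hence there is $c\in\R$ for which
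\[
u(y)=K(o,y)-c\,k(o,y)
\]
is harmonic. The function $u$ is constant on each sphere about $o$ and vanishes at $o$, so $u=0$ by the maximum principle. By invariance, $K=ck$.

Finally, choose $x,y$ with $f(x)\ne f(y)$. The integrand in \eqref{eq:average} is then continuous, nonnegative, and positive at the identity coset. Therefore $c>0$.
\end{proof}

\section{Construction of walls}\label{sec:walls}

\begin{thm}[Walls from a fibration]\label{thm:walls}
Suppose that $\B^n$ has a fibration, and let $c$ be its constant in Theorem \ref{thm:average}. Then $\B^n$ has a $G$-invariant measured wall structure whose wall metric satisfies
\begin{equation}\label{eq:bounds}
d\le\rho\le\min\{c^{-1}d,\ d+c^{-1}\log2\}.
\end{equation}
Moreover, for each $p\in[1,\infty)$ there is a continuous affine isometric action of $G$ on $L^p$ with $\|g\cdot0\|_p^p=\rho(o,go)$.
\end{thm}

We first record what this gives in arbitrary dimension.

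\begin{cor}\label{cor:large}
Suppose that a uniform lattice in $\PU(m,1)$ has a nonabelian free quotient. Then for every $n\le m$ the group $\SU(n,1)$ has an affine isometric action on $L^1$ with undistorted orbits.
\end{cor}

\begin{proof}
Some torsion-free subgroup $\G$ of finite index maps onto a free group of rank at least $4$, and hence onto the fundamental group of a closed surface of genus $2$. By the Siu--Beauville theorem \cite[Ch. 2]{ABCKT}, a compact K\"ahler manifold whose fundamental group has this property maps holomorphically onto a compact curve of genus at least $2$. Applying this to $\G\backslash\B^m$ and lifting to universal covers, we get a fibration of $\B^m$. Now apply Theorem \ref{thm:walls} and restrict the action to $\SU(n,1)$, which preserves the totally geodesic subspace $\B^n\subset\B^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:walls}]
Let $(\G,\theta,f)$ be the fibration, and let $(\mathcal H,\nu)$ be as in Example \ref{ex:disc}. The group $\G$ acts on $G\times\mathcal H$ by $\gamma(g,H)=(\gamma g,\theta(\gamma)H)$. This action is free and properly discontinuous, and it preserves $m\otimes\nu$. So
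\[
W=\G\backslash(G\times\mathcal H)
\]
is a manifold, and $c^{-1}m\otimes\nu$ descends to a smooth measure $\mu$ on it. The group $G$ acts on $W$ by $a[g,H]=[ga^{-1},H]$, preserving $\mu$. Put
\[
A_{[g,H]}=\{x\in\B^n\mid f(gx)\in H\}.
\]
This is well defined by the equivariance of $f$, and $A_{aw}=aA_w$. The set $\{(w,x)\mid x\in A_w\}$ is open.

If $\mathcal F\subset G$ is a Borel fundamental domain for $\G$, then $\mathcal F\times\mathcal H$ is a fundamental domain in $G\times\mathcal H$. Integrating first over $\mathcal H$, we find
\[
\rho(x,y)=\frac1c\int_{\G\backslash G}d_\D\big(f(gx),f(gy)\big)\,dm(g).
\]
By the Schwarz--Pick lemma, holomorphic maps $\B^n\to\D$ do not increase distances. Hence $\rho\le c^{-1}d$, and in particular $\rho$ is finite and continuous. Next, \eqref{eq:kd} for the disc and Theorem \ref{thm:average} give
\[
k\le\rho\le k+c^{-1}\log2 .
\]
By \eqref{eq:kd} for the ball, $\rho\le d+c^{-1}\log 2$ and the slope of $\rho$ is $1$. Then \eqref{eq:slope} yields $\rho\ge d$. This proves \eqref{eq:bounds}.

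For the last assertion, let $\pi(a)\varphi(w)=\varphi(a^{-1}w)$ be the isometric representation of $G$ on $L^p(W,\mu)$. It is strongly continuous, since compactly supported continuous functions are dense. The functions $h_x(w)=1_{A_w}(x)$ satisfy $h_x(a^{-1}w)=h_{ax}(w)$ and $\|h_x-h_y\|_p^p=\rho(x,y)$. Therefore
\[
a\cdot\varphi=\pi(a)\varphi+h_{ao}-h_o
\]
defines a continuous affine isometric action with $\|a\cdot0\|_p^p=\rho(o,ao)$.
\end{proof}

\section{Examples of fibrations}\label{sec:ex}

\subsection{Deligne--Mostow quotients}
Let $s_1,\dots,s_{n+3}\in(0,1)$ be weights with sum $2$, such that no subfamily has sum $1$. A configuration $(z_1,\dots,z_{n+3})\in(\PP^1)^{n+3}$ is {\em stable} if $\sum_{i:\,z_i=z}s_i<1$ for every $z\in\PP^1$. The quotient $Q$ of the set of stable configurations by $\mathrm{PGL}(2,\C)$ is a compact complex manifold of dimension $n$. If $i\neq j$ and $s_i+s_j<1$, the equation $z_i=z_j$ defines a divisor $D_{ij}\subset Q$.

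\begin{thm}[{Deligne--Mostow \cite[Secs. 10--11]{DMo}; see also \cite{Thu}}]\label{thm:DM}
Suppose that $m_{ij}=(1-s_i-s_j)^{-1}$ is an integer whenever $i\ne j$ and $s_i+s_j<1$. Then there are a uniform lattice $\G<\PU(n,1)$ and a holomorphic map $q:\B^n\to Q$ which induces an isomorphism $\G\backslash\B^n\cong Q$. The map $q$ has ramification order $m_{ij}$ along each component of $q^{-1}(D_{ij})$.
\end{thm}

\begin{prop}[{cf. \cite{Liv,Der}}]\label{prop:fib}
The balls $\B^2$ and $\B^3$ have fibrations.
\end{prop}

\begin{proof}
Take the weights
\[
\tfrac18(3,3,3,3,4)\quad\text{for }n=2,\qquad\qquad \tfrac18(3,3,3,3,3,1)\quad\text{for }n=3.
\]
A sum of some of the numerators is congruent to $0$ or $1$ modulo $3$, so it is never $8$. Each $m_{ij}$ is $2$, $4$ or $8$. Thus Theorem \ref{thm:DM} applies. In both cases $m_{ij}=4$ for $i,j\le4$, and no three of $z_1,\dots,z_4$ coincide in a stable configuration, since $9/8>1$.

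The cross-ratio of $z_1,\dots,z_4$ is therefore a nonconstant holomorphic map $\chi:Q\to\PP^1$. With a suitable ordering, its fibers over $0,1,\infty$ are
\[
D_{12}\cup D_{34},\qquad D_{14}\cup D_{23},\qquad D_{13}\cup D_{24}.
\]
So $\phi=\chi\circ q:\B^n\to\PP^1$ is nonconstant and $\G$-invariant, and all multiplicities of the divisors $\phi^*(0)$, $\phi^*(1)$, $\phi^*(\infty)$ are divisible by $4$.

Since $\frac14+\frac14+\frac14<1$, there is a Fuchsian triangle group $\Sigma<\PU(1,1)$ of signature $(4,4,4)$. Let $J:\D\to\Sigma\backslash\D=\PP^1$ be its quotient map, branched to order $4$ over $0,1,\infty$. By a {\em lift} of $\phi$ on an open set $U$ we mean a holomorphic map $f:U\to\D$ with $J\circ f=\phi$.

Lifts exist near every point $x$. This is clear if $\phi(x)\notin\{0,1,\infty\}$. Suppose that $\phi(x)=0$, the other two cases being alike. The ring of holomorphic germs at $x$ is factorial and its units have fourth roots, so $\phi$ is a fourth power near $x$. Near a point of $J^{-1}(0)$ we have $J=\zeta^4$ in a suitable coordinate $\zeta$, and a lift results.

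Two lifts on a connected open set differ by a unique element of $\Sigma$. Indeed, this holds near a point where $\phi\notin\{0,1,\infty\}$, and then everywhere by the identity theorem. Hence the germs of lifts form a covering space of $\B^n$. As $\B^n$ is simply connected, there is a global lift $f$, and it is nonconstant. For $\gamma\in\G$ the map $f\circ\gamma$ is another lift, so $f\circ\gamma=\theta(\gamma)\circ f$ for a unique $\theta(\gamma)\in\Sigma$. By uniqueness, $\theta$ is a homomorphism.
\end{proof}

\subsection{The constant in dimension two}

\begin{prop}\label{prop:const}
The fibration of $\B^2$ constructed above has $c=1/3$.
\end{prop}

\begin{proof}
Let $\omega_n=i\partial\bar\partial k(o,\cdot)$ on $\B^n$. This is an invariant K\"ahler form, with Ricci form $-2(n+1)\omega_n$. Applying $i\partial\bar\partial$ in the variable $y$ to \eqref{eq:average} gives $\int g^*f^*\omega_1\,dm(g)=c\,\omega_2$. We wedge with $\omega_2$ and evaluate at $o$ to get
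\[
c=\int_{\G\backslash\B^2}f^*\omega_1\wedge\omega_2\ \Big/\int_{\G\backslash\B^2}\omega_2^2 .
\]

For the weights $\frac18(3,3,3,3,4)$, a configuration is stable exactly when no three points coincide. So $Q=\overline{M}_{0,5}$ is the plane blown up at four points, with exceptional curves $D_{i5}$, and $\chi$ is the pencil of conics through these points. Let $\ell$ be the class of a line, $E=\sum_iD_{i5}$, and $F=2\ell-E$ the class of a fiber. The six divisors $D_{ij}$ with $i<j\le4$ add up to $3F$, and $m_{i5}=8$. The orbifold canonical class of $Q$ is thus
\[
\mathcal K=(-3\ell+E)+\tfrac34\cdot3F+\tfrac78E=\tfrac32\ell-\tfrac38E .
\]
Since $E^2=-4$, we have $\mathcal K^2=27/16$ and $\mathcal K\cdot F=3/2$. The orbifold canonical class of $\Sigma\backslash\D$ has degree $-2+3\cdot\frac34=\frac14$, so it pulls back to $F/4$. By the formula for the Ricci form, $\omega_2$ and $f^*\omega_1$ represent $\mathcal K/3$ and $F/8$, up to a common factor. Hence
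\[
c=\frac{(F/8)\cdot(\mathcal K/3)}{(\mathcal K/3)^2}=\frac13 .\qedhere
\]
\end{proof}

\section{Compression and median actions}\label{sec:comp}

\begin{proof}[Proof of Theorem \ref{mainA}]
The wall structure and part (\ref{A1}) are given by Theorem \ref{thm:walls} and Proposition \ref{prop:fib}, with $C=1/c$. By Proposition \ref{prop:const}, $C=3$ when $n=2$.

Let $\Lambda$ be as in part (\ref{A2}). The map $g\mapsto go$ is a quasiisometric embedding of $\Lambda$ in $\B^n$, so part (\ref{A1}) gives $\alpha_p^\#(\Lambda)\ge1/p$. The bound $\alpha_p^\#(\Lambda)\ge1/2$ follows from the case $p=2$ by the usual Gaussian construction (cf. \cite{NP}). Namely, realize the Hilbert space as a space of centered Gaussian variables generating a probability space. Orthogonal maps then extend to measure-preserving transformations, and on Gaussian variables the $L^p$-norm is a constant multiple of the $L^2$-norm. The matching upper bound is Theorem \ref{thm:NP} if $\Lambda$ is discrete. For $\Lambda=G$ it follows by restricting actions to a uniform lattice.

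For part (\ref{A3}), recall that $L^1$ is a median space, the median being taken pointwise. So part (\ref{A1}) provides the action. By Delzant--Py \cite{DP}, a K\"ahler group which acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex is virtually a product of surface groups and a free abelian group. A torsion-free uniform lattice in $G$ is a hyperbolic K\"ahler group of cohomological dimension $2n\ge4$, so it is not of this form. Every uniform lattice has such a subgroup of finite index.
\end{proof}

\section{Pluriharmonic part of an \texorpdfstring{$L^1$}{L1}-metric}\label{sec:pluri}

In this section and the next, $\rho$ and $\lambda$ are as in Theorem \ref{mainB}. Let $\Psi:(\B^n,\rho)\to L^1$ be an isometric map. We now let $(W,\mu)$ denote $[0,1]\times\R$ with Lebesgue measure. Let $h_x$ be the indicator function of $\{(\tau,s)\mid s<\Psi(x)(\tau)\}$, and put $\Phi(x)=h_x-h_o$. Then $\Phi(o)=0$, each difference $\Phi(x)-\Phi(y)$ takes values in $\{-1,0,1\}$, and
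\begin{equation}\label{eq:Phi}
\|\Phi(x)-\Phi(y)\|_1=\|\Phi(x)-\Phi(y)\|_2^2=\rho(x,y).
\end{equation}
In particular, $\Phi$ is continuous with values in both $L^1(W)$ and $L^2(W)$. By polarization,
\begin{equation}\label{eq:polar}
2\big(\Phi(x)-\Phi(y),\,\Phi(x')-\Phi(y')\big)=\rho(x,y')+\rho(y,x')-\rho(x,x')-\rho(y,y').
\end{equation}

We will show that the coordinate functions of the ball can be recovered from $\Phi$ with bounded coefficients.

\begin{thm}[Reproducing formula]\label{thm:Y}
There is a measurable map $Y:W\to\R^{2n}$ such that
\begin{enumerate}[(a)]
\setlength\itemsep{0em}
\item $|Y|\le2/\pi$ almost everywhere,\label{Ya}
\item $\int_W|Y|^2\,d\mu=n\lambda$,\label{Yb}
\item $\int_W\Phi(y)\,Y\,d\mu=\frac\lambda2\,y$ for every $y\in\B^n$.\label{Yc}
\end{enumerate}
\end{thm}

The proof uses averages of $\Phi$ over large spheres. For $x\in\B^n$ and $T>0$, choose $R$ uniformly in $[T,2T]$, and then a point uniformly on the Riemannian sphere of radius $R$ about $x$. Let $\sigma_T^x$ be the law of this point. Put
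\[
F_T(x,y)=\int\rho(z,y)\,d\sigma_T^x(z),\qquad \Phi_T(x)=\int\Phi(z)\,d\sigma^x_T(z)\in L^2(W).
\]
The function $F_T$ is $G$-invariant. Hence it is symmetric, and constant on the diagonal.

\begin{lem}\label{lem:limit}
For all $x,y$, we have $F_T(x,y)-F_T(x,x)\to\lambda k(x,y)$ as $T\to\infty$.
\end{lem}

\begin{proof}
We may assume that $x=o$. Write $z=(\tanh R)\xi$ with $|\xi|=1$. By \eqref{eq:k}, as $R\to\infty$,
\[
d(z,y)-R\ \longrightarrow\ b(\xi):=\log|1-\herm{\xi,y}|-\tfrac12\log(1-|y|^2)
\]
uniformly in $\xi$. By \eqref{eq:unif} and the continuity of $\rho$ at $0$, it follows that $\rho(z,y)-\rho(R+b(\xi))\to0$ uniformly. Since $b$ is bounded, \eqref{eq:unif} also gives
\begin{align*}
\frac1T\int_T^{2T}\big(\rho(R+b(\xi))-\rho(R)\big)\,dR
&=\frac1T\left(\int_{2T}^{2T+b(\xi)}\rho(R)\,dR-\int_T^{T+b(\xi)}\rho(R)\,dR\right)\\
&=b(\xi)\,\frac{\rho(2T)-\rho(T)}{T}+O(1/T).
\end{align*}
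This tends to $\lambda b(\xi)$ uniformly in $\xi$. The function $\log|1-\herm{\xi,y}|$ is pluriharmonic in $\xi$ near the closed unit ball and vanishes at $\xi=0$. So the average of $b$ over the unit sphere is $-\frac12\log(1-|y|^2)=k(o,y)$.
\end{proof}

\begin{lem}\label{lem:bounded}
For all $x,y$ and $T$, we have $\|\Phi_T(x)-\Phi_T(y)\|_2^2\le\rho(x,y)$.
\end{lem}

\begin{proof}
Let $I(x,y)=\iint\rho\,d\sigma_T^x\,d\sigma_T^y=\int F_T(x,z)\,d\sigma_T^y(z)$. By invariance, $I(x,x)=I(y,y)$. Integrating \eqref{eq:polar} and using the symmetry of $F_T$, we get
\[
\|\Phi_T(x)-\Phi_T(y)\|_2^2=I(x,y)-I(y,y)=\int\big(F_T(z,x)-F_T(z,y)\big)\,d\sigma_T^y(z).
\]
The last integrand is at most $\rho(x,y)$ by the triangle inequality.
\end{proof}

Let $\mathcal E\subset L^2(W)$ be the closed linear span of the vectors $\Phi(y)$, and put
\[
\beta(x,y)=-\frac12\log|1-\herm{x,y}|=\frac12\sum_{j\ge1}\frac{\re\big(\herm{x,y}^j\big)}{j}.
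\]
This function is pluriharmonic in each variable, and $\beta(x,o)=0$.

\begin{lem}\label{lem:V}
There is a continuous map $V:\B^n\to\mathcal E$ such that, for all $x,y$,
\[
\big(V(x),\Phi(y)\big)=\big(V(x),V(y)\big)=\lambda\beta(x,y),
\]
and $|V(x)-V(y)|\le1$ almost everywhere on $W$.
\end{lem}

\begin{proof}
Let $V_T(x)=\Phi_T(x)-\Phi_T(o)\in\mathcal E$. By \eqref{eq:polar}, Lemma \ref{lem:limit} and \eqref{eq:k},
\begin{align*}
\big(V_T(x),\Phi(y)\big)&=\tfrac12\big(F_T(x,o)+F_T(o,y)-F_T(x,y)-F_T(o,o)\big)\\
&\longrightarrow\tfrac\lambda2\big(k(x,o)+k(o,y)-k(x,y)\big)=\lambda\beta(x,y).
\end{align*}
By Lemma \ref{lem:bounded}, the vectors $V_T(x)$ are bounded as $T\to\infty$. Hence they converge weakly to a vector $V(x)\in\mathcal E$ with $(V(x),\Phi(y))=\lambda\beta(x,y)$. The mean value property of $\beta(x,\cdot)$ now gives $(V(x),V_T(y))=\lambda\beta(x,y)$ for every $T$. Letting $T\to\infty$, we get $(V(x),V(y))=\lambda\beta(x,y)$. This identity implies that $V$ is norm continuous.

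The set $\{\varphi\in L^2(W)\mid|\varphi|\le1\text{ a.e.}\}$ is closed and convex, hence weakly closed. It contains all differences $\Phi(z)-\Phi(z')$. So it contains their averages $V_T(x)-V_T(y)$, and also the weak limit $V(x)-V(y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Y}]
For a unit vector $v\in\C^n$ and $0<r<1$, define
\[
Y_v=\frac1{\pi r}\int_{-\pi}^{\pi}V(re^{it}v)\cos t\,dt
=\frac1{\pi r}\int_{-\pi/2}^{\pi/2}\big(V(re^{it}v)-V(-re^{it}v)\big)\cos t\,dt\ \in\mathcal E .
\]
In the series for $\beta(re^{it}v,y)$, only the term $j=1$ survives integration against $\cos t$. So Lemma \ref{lem:V} gives
\begin{equation}\label{eq:Yv}
\big(Y_v,\Phi(y)\big)=\big(Y_v,V(y)\big)=\frac\lambda2\,v\cdot y,\qquad y\in\B^n.
\end{equation}
An element of $\mathcal E$ is determined by its inner products with the vectors $\Phi(y)$. Therefore $Y_v$ does not depend on $r$, and $v\mapsto Y_v$ is the restriction of a real linear map. Choose a real orthonormal basis $e_1,\dots,e_{2n}$ and put $Y=\sum_jY_{e_j}e_j$. Then $Y_v=Y\cdot v$ almost everywhere, and \eqref{eq:Yv} gives (\ref{Yc}).

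The second expression for $Y_v$ shows that $|Y_v|\le2/(\pi r)$ almost everywhere. Letting $r\to1$ and taking a countable dense set of unit vectors $v$, we obtain (\ref{Ya}). Finally, by \eqref{eq:Yv},
\[
\|Y_v\|_2^2=\frac1{\pi r}\int_{-\pi}^\pi\big(Y_v,V(re^{it}v)\big)\cos t\,dt=\frac{\lambda}{2\pi}\int_{-\pi}^\pi\cos^2t\,dt=\frac\lambda2 .
\]
Summing over the basis gives (\ref{Yb}).
\end{proof}

\section{Lower bounds for distortion}\label{sec:dist}

Below, $dv$ is the uniform probability measure on the unit sphere of $\R^{2n}$. We use the standard formulas
\begin{equation}\label{eq:moments}
\kappa:=\int|v_1|\,dv=\frac{4^n}{\pi n}\binom{2n}{n}^{-1},\qquad
\int v_1^{2j}\,dv=\frac{1\cdot3\cdots(2j-1)}{2n(2n+2)\cdots(2n+2j-2)}\le\Big(\frac{j}{2n}\Big)^j .
\end{equation}

\begin{proof}[Proof of Theorem \ref{mainB}(\ref{B1})]
We take the divergence of the reproducing formula. We may assume that $L=\sup_{t>0}\rho(t)/t$ is finite. Let $0<\delta<1$, and let $\eta\ge0$ be a smooth function on $\R^{2n}$, supported in $\{|y|\le\delta\}$, with Lebesgue integral one. Define
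\[
Z=-\int\Phi(y)\,\nabla\eta(y)\,dy\ \in L^1(W;\R^{2n}),
\]
where the gradient is euclidean. For a unit vector $v$, a change of variables gives the following limit in $L^1(W)$:
\[
Z\cdot v=\lim_{s\to0}\int\frac{\Phi(y+sv)-\Phi(y)}{s}\,\eta(y)\,dy .
\]
By \eqref{eq:Phi}, $\|\Phi(y+sv)-\Phi(y)\|_1\le L\,d(y+sv,y)$. Hence $\|Z\cdot v\|_1\le L/(1-\delta^2)$. Averaging over $v$, we get
\[
\kappa\int_W|Z|\,d\mu\le\frac{L}{1-\delta^2}.
\]
On the other hand, Theorem \ref{thm:Y}(\ref{Yc}) and integration by parts give
\[
\int_WZ\cdot Y\,d\mu=-\frac\lambda2\int y\cdot\nabla\eta(y)\,dy=n\lambda .
\]
Since $|Y|\le2/\pi$, we conclude that $n\lambda\le 2L/(\pi\kappa(1-\delta^2))$. Letting $\delta\to0$,
\[
L\ge\frac{\pi n\kappa}{2}\,\lambda=2^{2n-1}\binom{2n}{n}^{-1}\lambda .
\]
The second inequality in (\ref{B1}) follows from $\binom{2n}{n}\le4^n/\sqrt{\pi n}$.
\end{proof}

The same proof applies when $n=1$. There the constant is $1$, and Example \ref{ex:disc} gives equality.

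\begin{proof}[Proof of Theorem \ref{mainB}(\ref{B2})]
Let $r=\tanh1$, so that $d(o,rv)=1$ for unit vectors $v$. By Theorem \ref{thm:Y}(\ref{Yc}),
\[
\frac{\lambda r}{2}=\iint\Phi(rv)\,(Y\cdot v)\,d\mu\,dv .
\]
The function $|\Phi(rv)|$ is the indicator of a set of measure $\rho(1)$. For an integer $j\ge1$, H\"older's inequality and \eqref{eq:moments} therefore give
\[
\frac{\lambda r}2\le\rho(1)^{1-\frac1{2j}}\,\sqrt{\frac j{2n}}\,\left(\int_W|Y|^{2j}\,d\mu\right)^{\frac1{2j}} .
\]
By Theorem \ref{thm:Y}(\ref{Ya}),(\ref{Yb}) and \eqref{eq:slope}, we have $\int|Y|^{2j}\,d\mu\le n\lambda\le n\rho(1)$. Take $j=\lceil\log n\rceil$. Then $j\le2\log n$ and $n^{1/(2j)}\le\sqrt e$. Hence
\[
\lambda\le\frac{2\sqrt e}{\tanh1}\sqrt{\frac{\log n}{n}}\ \rho(1),
\]
and $2\sqrt e/\tanh 1<5$.
\end{proof}

Let $\B^\infty$ be the unit ball of an infinite-dimensional complex Hilbert space, with the distance $d$ defined by \eqref{eq:k}.

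\begin{cor}[Infinite dimension]\label{cor:infinite}
Let $\rho$ be a pseudo-metric on $\B^\infty$ which is a continuous function of $d$. If $\rho$ embeds isometrically in $L^1$, then $\rho(t)=o(t)$ as $t\to\infty$.
\end{cor}

\begin{proof}
The restriction of $\rho$ to $\B^n\subset\B^\infty$ satisfies the hypotheses of Theorem \ref{mainB}, and neither $\lambda$ nor $\rho(1)$ depends on $n$. Letting $n\to\infty$ in part (\ref{B2}) gives $\lambda=0$.
\end{proof}

\end{document}
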